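# Optimal Arakelov inequalities for families of curves over bases of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(B,D)$ be a log smooth projective pair with $K_B+D$ pseudo-effective. We prove that $\frac53(g-1)(K_B+D)-\kappa$ is pseudo-effective for every smooth family of curves of genus $g\ge2$ over $B\setminus D$. The constant is optimal for every genus and every dimension of $B$. This determines the best coefficient, $5/12$, in the Arakelov inequality of Kovács and Taji for families of curves. We also prove a version for arbitrary bases and nodal fibers.

## 1. Introduction

Finiteness theorems for families of varieties rest on estimates for the degree of the moduli map. Any uniform estimate is enough for that purpose. The best constant carries more information, since it measures how fast a family can move in moduli over a given base.

The model estimate comes from Arakelov's solution of the Shafarevich conjecture [Ara71]. Let $f:X\to B$ be a non-isotrivial semistable family of canonically polarized $n$-folds over a curve, smooth outside $D$, and put $r_m=\operatorname{rank}f_*\omega^m_{X/B}$. In the form due to Viehweg and Zuo [VZ06], the estimate reads
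$$\deg f_*\omega^m_{X/B}\le \tfrac n2\,mr_m\deg(K_B+D).\tag{$\star$}$$

Kovács and Taji [KT22] treated bases of arbitrary dimension $d$. If $K_B+D$ is pseudo-effective, $H$ is ample and $m$ is sufficiently divisible, their main theorem gives
$$c_1(f_*\omega^m_{X/B})\cdot H^{d-1}\le\big(d^{\gamma_m}a_m(K_B+D)+(1+mr_m)D\big)\cdot H^{d-1}+H^d,$$
where $a_m\ge nm^2r_m$ and $\gamma_m$ is ineffective. Explicit constants have since been obtained by Hodge theory (see §1.2). For arbitrary polarizations these arguments cannot go below the coefficient $n/2$ of $(\star)$, because they also apply to subsheaves of $f_*\omega^m_{X/B}$, and some subsheaves attain it.

We find the optimal inequality when the fibers are curves. Let $\kappa$ be the class on $B$ induced by the ample class $\kappa_1$ on $\overline M_g$.

**Theorem 1.1** (see Theorem 5.3 for a more general version). *Let $B$ be a smooth projective variety of dimension $d$, and $D$ a reduced simple normal crossing divisor with $K_B+D$ pseudo-effective. For every smooth projective family of curves of genus $g\ge2$ over $B\setminus D$, the class*
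$$\tfrac53(g-1)(K_B+D)-\kappa$$
*is pseudo-effective. For all $g\ge2$ and $d\ge1$ there are examples in which this class is numerically trivial and $\kappa\not\equiv0$.*

**Corollary 1.2.** *Let $f:X\to B$ be a smooth compactification of such a family. Let $D_0\le D$ be the sum of the components along which the family does not have semistable reduction. For every $m\ge1$ and every ample Cartier divisor $H$,*
$$c_1(f_*\omega^m_{X/B})\cdot H^{d-1}\le mr_m\Big(\tfrac5{12}(K_B+D)+D_0\Big)\cdot H^{d-1}.$$
*The same holds with any movable curve class in place of $H^{d-1}$. If $K_B+D$ is not pseudo-effective, it holds with $K_B+D+(d+1)H$ in place of $K_B+D$. For each $g$ and $d$, no coefficient smaller than $5/12$ works for arbitrarily large $m$.*

The case $d=1$ does not formally imply the others. Restricting to complete intersections of members of $|kH|$ replaces $K_B+D$ by $K_B+D+(d-1)kH$. Most of the paper is devoted to avoiding this loss.

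We do not determine the optimal coefficient for fibers of dimension $n\ge2$. Fiber powers of our examples show that it is at least $5n/12$.

### 1.1. Outline of the proof

In Section 3 we use discriminants of quadratic differentials to represent $6\kappa$ by a cocycle on the mapping class group that is bounded by $5(g-1)$. In Section 4 we combine this cocycle with $L^2$ sections on the monodromy cover of the base. This proves the inequality on every class $\theta^{d-1}$ with $\theta$ nef and $\theta^d=0$.

In Section 5 we pass to a log canonical model and let $\theta$ be the divisor at the nef threshold. If $\theta$ has numerical dimension $d-1$, Section 4 applies. If it has smaller numerical dimension, Higgs sheaves give a stronger bound. If $\theta$ is big, we use subadjunction and induction on $d$.

### 1.2. Related results

Shentu [She26] proved Arakelov inequalities with explicit constants for families of pairs and movable classes. For the particular polarization $K_B+D$, assumed nef and big, Xu [Xu26] and Pfammatter [Pfa26] obtain the coefficient $n/(d+1)$. For that polarization and $d\ge2$, their bound is stronger than ours.

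Over curves, Vojta [Voj88] proved $\deg\kappa\le(2g-2)\deg(K_B+D)$. The constant in Theorem 1.1 is $5/6$ of his. Improvements of Vojta's inequality for Kodaira fibrations appear in [CS26] and [SK26].

Several of our ideas come from elsewhere:

- Hamenstädt [Ham20] studied $\kappa$ through bounded cohomology and differentials with multiple zeros.
- The class of the double zero locus is computed in [KZ13]. The value of $\kappa$ in our examples is implicit in [EKZ14].
- Smoothing bounded cocycles by measure-valued maps is due to Gromov [Gro82], and taking limits of Bergman kernels in towers is due to Kazhdan [Kaz75].
- Lemma 4.1 uses the lift zonoid of [KM98].
- Lemma 5.1 is a variant of the construction in [VZ06]. Its dependence on the rank is also exploited in [Xu26] and [Pfa26].

## 2. Preliminaries and background

We work over $\mathbb C$. An *snc pair* $(B,D)$ is a smooth projective variety with a reduced simple normal crossing divisor. We put $V=B\setminus D$ and $d=\dim B$. We write $L\preceq M$ if $M-L$ is pseudo-effective. This can be tested on movable curves [BDPP13].

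**Notation 2.1.** Given a family of stable curves of genus $g$ over $V$, choose a generically finite $\gamma:B'\to B$ over which it extends to a stable family $f'$. Push $f'_*(c_1(\omega)^2)$ and $c_1(f'_*\omega^m)$ forward to $B$ and divide by $\deg\gamma$. The resulting classes $\kappa$ and $\lambda_m$ do not depend on $\gamma$. Put
$$N=10(g-1),\qquad \tau=6\kappa/N.$$
Theorem 1.1 then asserts that $\tau\preceq K_B+D$.

On the base of a stable family, the Deligne pairing $\mathscr L=\langle\omega^2,\omega^3\rangle$ has class $N\tau$. Let $\overline M$ be the normalization of $\overline M_g$ in the level three moduli space. It carries a stable family [dJ96, 2.24], for which $\tau$ is ample.

A *cover* of $(B,D)$ is a generically finite morphism of snc pairs $\gamma:(B',D')\to(B,D)$ that is étale over $V$, with $D'=\gamma^{-1}(D)$. It satisfies
$$\gamma^*(K_B+D)\preceq K_{B'}+D',\qquad \gamma_*(K_{B'}+D')=\deg\gamma\cdot(K_B+D).\tag{2.1}$$

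**Theorem 2.2.**

1. [CP19, Thm. 1.3] *Let $(B,D)$ be an snc pair and $\Lambda$ a nef $\mathbb R$-divisor with $K_B+D+\Lambda$ pseudo-effective. Then $\det\mathscr F\preceq K_B+D+\Lambda$ for every subsheaf $\mathscr F\subset\Omega^1_B(\log D)$.*
2. [VZ02], [CP19] *If $V$ carries a smooth family of curves of genus $g\ge 2$ of maximal variation, then $K_B+D$ is big.*
3. [GT22, Thm. C] *Let $(Y,\Delta)$ be a projective log canonical (lc) $\mathbb Q$-pair of dimension $d$ with $H=K_Y+\Delta$ ample. Then every nonzero subsheaf of $\Omega_Y^{[1]}(\log\lfloor\Delta\rfloor)$ has $H$-slope at most $H^d/d$.*

Items (1) and (3) are stated in the references for orbifold cotangent sheaves, which contain the pullbacks of the logarithmic ones. For (1), approximate $\Lambda$ by general ample $\mathbb Q$-divisors with small coefficients and add these to the boundary.

### 2.1. Quadratic differentials

Let $\mathcal T$ be Teichmüller space, $G$ the mapping class group, and $\mathcal Q\to\mathcal T$ the bundle of nonzero holomorphic quadratic differentials. Write $\operatorname{hor}(q)$ for the horizontal measured foliation of $q$. We use the following standard facts.

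**(Q1)** For $X\in\mathcal T$ and a nonzero measured foliation $F$, there is a unique differential $q_F(X)$ on $X$ with horizontal foliation $F$. It is continuous in $(X,F)$ [HM79].

**(Q2)** The map $q\mapsto(\operatorname{hor}(q),\operatorname{hor}(-q))$ is a homeomorphism onto the open set of filling pairs [GM91]. So a filling pair determines a point $X(F,F')\in\mathcal T$ at which $q_{F'}=-q_F$.

**(Q3)** For almost every $q$, the foliation $\operatorname{hor}(q)$ has no saddle connection and is uniquely ergodic [KMS86]. It then fills with every foliation not proportional to it.

**(Q4)** The periods of $\sqrt q$ are local coordinates on each stratum. A stratum with $k$ distinct zeros has dimension $2g-2+k$, or $2g-1+k$ if it consists of squares. In particular, a stratum with a multiple zero has dimension at most $6g-7$, and equality forces all zeros to have order at most two.

**(Q5)** The horizontal leaf space of $q$ on the universal cover is a metric $\mathbb R$-tree that depends only on $F=\operatorname{hor}(q)$. Its branch points are the singular leaves.

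Let $\operatorname{Ht}(F)\subset\mathbb R$ be the $\mathbb Q$-span of the distances between these branch points. For every $q$ with $\operatorname{hor}(q)=F$, this is also the span of the imaginary parts of the periods of the saddle connections of $q$. Hence $\dim_{\mathbb Q}\operatorname{Ht}(F)$ is at most the dimension of the stratum of $q$. It is strictly smaller if $q$ has a horizontal saddle connection.

## 3. Discriminants and a bounded cocycle

### 3.1. The discriminant

For $q\in\mathcal Q$, the fiberwise derivative of $q$ along $Z=\operatorname{div}q$ is a section of $\omega^3|_Z$. Its norm is an element
$$\operatorname{disc}(q)\in\langle\mathcal O(Z),\omega^3\rangle\cong\mathscr L.$$
It is holomorphic in $q$ and $G$-equivariant, and it vanishes exactly when $q$ has a multiple zero. Replacing $q$ by $aq$ multiplies the norm by $a^{4g-4}$ and the isomorphism by $a^{6g-6}$. Therefore
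$$\operatorname{disc}(aq)=a^N\operatorname{disc}(q).\tag{3.1}$$
The same construction applies on stable curves when $Z$ is finite and avoids the nodes.

Call a foliation $F$ *regular* if $q_F(X)$ has simple zeros for all $X$. Call $q$ *generic* if it has simple zeros and $\dim\operatorname{Ht}(\operatorname{hor}(e^{i\phi}q))\ge6g-7$ for all $\phi$. If the last condition fails, two independent rational homology classes have $\mathbb R$-collinear periods. So almost every $q$ is generic.

**Lemma 3.1.** *If $\dim\operatorname{Ht}(F)=6g-6$, then $F$ is regular. If $\dim\operatorname{Ht}(F)\ge6g-7$ and $F$ is not regular, there is an integer $k$ with the following property. For every $X$, the multiple zeros and horizontal saddle connections of $q_F(X)$ form $k$ disjoint sets, called cores. Each core is a double zero or a saddle connection joining two distinct simple zeros.*

*Proof.* Suppose that some $q_F(X')$ has a multiple zero. By (Q4) and (Q5), $\dim\operatorname{Ht}(F)\le6g-7$. If equality holds, $q_F(X')$ has zeros of order at most two and no horizontal saddle connection. All branch points of the tree then have valence three or four.

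It follows that each singular leaf of $q_F(X)$ on the universal cover is a tripod, a four-pronged star, or two trivalent vertices joined by an edge. In the last case the two vertices have distinct images on the surface, since no nontrivial deck transformation preserves a compact edge. Take for $k$ the number of orbits of four-valent points. ∎

Call $F$ *typical* if $\dim\operatorname{Ht}(F)=6g-6$ and $F$ is uniquely ergodic. Typical foliations are regular and dense. To speak of winding numbers, fix a continuous trivialization of $\mathscr L$ over $\mathcal T$.

**Lemma 3.2.** *Let $q$ be generic and put $F_\phi=\operatorname{hor}(e^{i\phi}q)$. Let $\Phi:[0,\pi]\times[0,1]\to\mathcal Q$ be continuous, with*
$$\Phi(\phi,0)=e^{i\phi}q,\qquad\operatorname{hor}\Phi(\phi,u)=F_\phi.$$
*If $\operatorname{disc}\Phi$ has no zero on the boundary of the rectangle, then its winding number along the counterclockwise boundary is nonnegative.*

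*Proof.* Suppose that the segment $\phi=\phi_0$ contains a zero. Then Lemma 3.1 applies to $F_{\phi_0}$.

Enclose the $j$-th core of $\Phi(\phi_0,u)$ in a small disc containing no other zero. For nearby differentials, let $t_j$ be the integral of a square root around this disc. If the two zeros in the disc are distinct, they are joined there by a saddle connection of period $\pm t_j/2$.

Near a double zero, Weierstrass preparation writes the differential as $(x^2-a)v(x)\,dx^2$ with $v$ a unit. Both $t_j$ and the corresponding factor of the discriminant are then $a$ times a unit. Thus $\operatorname{disc}\Phi$ is locally $t_1\cdots t_k$ times a nowhere vanishing continuous function.

The number $\operatorname{Im}t_j(\phi,u)$ lies in the countable set $\operatorname{Ht}(F_\phi)$, so it is locally independent of $u$. In particular $t_j$ stays real along $\phi=\phi_0$, and each disc still contains a core for nearby $u$. We can therefore continue the functions $t_j$ to a strip around the whole segment.

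Choose their signs so that $t_j(\phi_0,0)>0$. Throughout the strip,
$$\operatorname{Im}t_j(\phi,u)=\operatorname{Im}t_j(\phi,0)=t_j(\phi_0,0)\sin\frac{\phi-\phi_0}2.$$
So all zeros in the strip lie on the segment. The winding number of $t_j$ around the strip is $0$ if $t_j(\phi_0,1)>0$, and $1$ if $t_j(\phi_0,1)<0$. By compactness only finitely many segments contain zeros. Adding their contributions proves the lemma. ∎

### 3.2. The cocycle

Let $\mathcal P\to\mathcal T$ be the universal cover of the circle bundle $\mathscr L^\times/\mathbb R_{>0}$. It is a principal $\mathbb R$-bundle, normalized so that a full turn has length one. The elements of $G$ together with their lifts to $\mathcal P$ form a central extension
$$1\to\langle z\rangle\to\widetilde G\to G\to1,$$
where $z$ is translation by $1$. A smooth family over $V$ induces a homomorphism $\pi_1(\mathscr L^\times|_V)\to\widetilde G$ sending the fiber loop to $z$.

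A regular foliation $F$ defines the section $X\mapsto\operatorname{disc}q_F(X)$ of the circle bundle. A *lift of $F$* is a lift $\sigma:\mathcal T\to\mathcal P$ of this section. For lifts $\sigma,\sigma'$ of a filling pair $F,F'$, put
$$h(\sigma,\sigma')=(\sigma'-\sigma)\big(X(F,F')\big).$$
This is an integer by (3.1), since $N$ is even. By continuity it does not change when $F$ or $F'$ is rescaled. If $F$ and $F'$ are proportional, let $h(\sigma,\sigma')$ be the constant $\sigma'-\sigma$. The function $h$ is antisymmetric and $\widetilde G$-invariant.

**Proposition 3.3.** *Let $\sigma_i$ be lifts of regular foliations $F_1,F_2,F_3$, any two of which fill or are proportional. Then*
$$c=h(\sigma_1,\sigma_2)+h(\sigma_2,\sigma_3)+h(\sigma_3,\sigma_1)$$
*satisfies $|c|\le N/2$.*

*Proof.* If two of the foliations are proportional, then $c=0$. Otherwise put $X_{ij}=X(F_i,F_j)$, $q=q_{F_1}(X_{12})$ and $F_\phi=\operatorname{hor}(e^{i\phi}q)$.

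The integer $c$ is independent of the lifts. By (Q1) and (Q2), it is locally constant on regular filling triples. After a perturbation we may therefore assume that $F_3$ is typical, that $q$ is generic, and that $q\notin\mathbb C\,q_{F_3}(X_{12})$. Then $F_3$ fills with every $F_\phi$.

Choose a continuous map $Y:[0,\pi]\times[0,1]\to\mathcal T$ with $Y(\phi,0)=X_{12}$ and $Y(\phi,1)=X(F_\phi,F_3)$. Put $\Phi=q_{F_\phi}(Y(\phi,u))$. The left and right sides have horizontal foliations $F_1$ and $F_2$, and $\Phi=-q_{F_3}$ on the top side. By (3.1), the winding number of $\operatorname{disc}\Phi$ is
$$\tfrac N2+[\sigma_2(X_{23})-\sigma_2(X_{12})]+[\sigma_3(X_{13})-\sigma_3(X_{23})]+[\sigma_1(X_{12})-\sigma_1(X_{13})]=\tfrac N2-c.$$
Lemma 3.2 gives $c\le N/2$. Exchanging two foliations gives $-c\le N/2$. ∎

Fix a lift $\sigma_*$ of a typical foliation. For $a,b\in\widetilde G$ put $h(a,b)=h(a\sigma_*,b\sigma_*)$. This function is left invariant and antisymmetric, and $h(a,zb)=h(a,b)+1$. The cocycle
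$$c(a_0,a_1,a_2)=h(a_0,a_1)+h(a_1,a_2)+h(a_2,a_0)$$
descends to $G^3$ and satisfies $|c|\le N/2$.

Consider a stable family over a disc that is smooth away from the origin. Restricting a nowhere vanishing section of $\mathscr L$ to a circle around the origin gives a conjugacy class in $\widetilde G$. We call its elements *meridians*.

**Lemma 3.4.** *For every meridian $\mathfrak m$ there is a function $u:\widetilde G\to\mathbb R$ such that*
$$u(\mathfrak ma)=u(a),\qquad u(za)=u(a)+1,\qquad|h(a,b)+u(a)-u(b)|\le N/2.$$

*Proof.* It suffices to show that $h(1,\mathfrak m^k)$ is bounded for $k\in\mathbb Z$. Indeed, we may then take $u(a)=\sup_kh(\mathfrak m^k,a)$.

Since $c$ is bounded, this property is preserved by conjugation and by products of commuting elements. The Kuranishi family shows that every meridian is a product of commuting meridians of degenerations with a single node $xy=t$. The conjugacy class of such a meridian depends only on the topological type of its vanishing cycle, because the corresponding boundary stratum is connected. So one example for each vanishing cycle is enough.

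Take a differential with a flat cylinder around the given cycle. Cylinders persist under small deformations. After perturbing and rotating, we may assume that the differential is generic and that the cylinder is horizontal. The boundary of the maximal cylinder contains a closed chain of horizontal saddle connections. Hence the horizontal foliation $F$ is regular, by Lemma 3.1.

Varying the height and twist of the cylinder gives a plumbing family $xy=t$ with differentials $q_t$ equal to a constant multiple of $(dx/x)^2$ near the node. The section $\operatorname{disc}q_t$ vanishes nowhere, including at $t=0$. On the circle corresponding to the original height, the horizontal foliation is constantly $F$. So this meridian fixes a lift $\sigma$ of $F$. Proposition 3.3, applied to $\sigma_*,\mathfrak m^k\sigma_*,\sigma$, gives $|h(1,\mathfrak m^k)|\le N/2$. ∎

## 4. Square integrable sections and Milnor–Wood inequalities

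In this section $(B,D)$ is an snc pair carrying a stable family that is smooth over $V$. Let $\Gamma\subset G$ be the monodromy group and $\widetilde V\to V$ the associated Galois covering. Line bundles on $B$ are given smooth metrics. The $L^2$ norm of a $d$-form with values in such a bundle requires no choice of volume form.

### 4.1. From sections to inequalities

**Lemma 4.1.** *Let $\xi_0,\xi_1,\xi_2$ be independent copies of a square integrable random vector $\xi\in\mathbb R^2$ of mean zero. Then*
$$\mathbb E\,\big|\det\big((1,\xi_0),(1,\xi_1),(1,\xi_2)\big)\big|\le\frac3\pi\,\mathbb E|\xi|^2.$$

*Proof.* By approximation, assume that $\xi$ takes finitely many values $v_i$, with probabilities $p_i$. The left side is six times the volume of the zonotope $\sum_i[0,p_i(1,v_i)]\subset\mathbb R^3$.

The slice of this zonotope at height $t\in[0,1]$ has support function $H(t,\phi)=\int_0^tQ_\phi$, where $Q_\phi$ is the decreasing rearrangement of $\langle\xi,e^{i\phi}\rangle$. Its area is
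$$\tfrac12\int_0^{2\pi}\big(H^2-(\partial_\phi H)^2\big)\,d\phi\le\tfrac12\int_0^{2\pi}H^2\,d\phi.$$
Since $H(0,\phi)=H(1,\phi)=0$, Wirtinger's inequality gives $\int_0^1H^2dt\le\pi^{-2}\,\mathbb E\langle\xi,e^{i\phi}\rangle^2$. So the volume is at most $\mathbb E|\xi|^2/(2\pi)$. ∎

**Proposition 4.2.** *Let $L$ be a line bundle on $B$. Suppose that $\widetilde V$ carries a nonzero square integrable holomorphic $L$-valued $d$-form $\zeta$. Then, for every nef class $\theta$,*
$$\tau\cdot\theta^{d-1}\le2(K_B+D+L)\cdot\theta^{d-1}.$$

*Proof.* **Step 1: a family of probability measures.** In local frames pulled back from $B$, put $\zeta_\gamma(x)=\zeta(\gamma^{-1}x)$ and $\varphi=\log\sum_{\gamma\in\Gamma}|\zeta_\gamma|^2$. This is a plurisubharmonic weight on $(K_B+L)|_V$, and $e^\varphi$ is integrable. Near $D=\{x_1\cdots x_k=0\}$, the mean value inequality bounds $|x_1\cdots x_k|^2e^\varphi$. So $\varphi$ extends to a plurisubharmonic weight on $K_B+D+L$.

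By continuity in $\theta$, it suffices to prove the inequality on a smooth complete intersection curve $C\not\subset D$ with $\varphi|_C\not\equiv-\infty$. Choose $x_0\in C\setminus D$ and put $S=C\setminus(D\cup\{x_0\})$. On the universal cover of $S$, define probability measures on $\Gamma$ by
$$p(\gamma)=|\zeta_\gamma|^2e^{-\varphi}.$$
After cancelling common zeros of the $\zeta_\gamma$, the map $p$ is smooth with values in $\ell^1(\Gamma)$, and it is equivariant.

In a local coordinate $x+iy$, the vector $\xi(\gamma)=\nabla p(\gamma)/p(\gamma)$ has mean zero with respect to $p$. Differentiating $\varphi$ gives
$$\mathbb E|\xi|^2=4\operatorname{Var}(\zeta'_\gamma/\zeta_\gamma)\le\Delta\varphi.$$
Consequently
$$\int_S\mathbb E|\xi|^2\,dx\,dy\le4\pi(K_B+D+L)\cdot C.\tag{4.1}$$
Consider the following two-form on $S$:
$$\Omega=\sum c(\gamma_0,\gamma_1,\gamma_2)\,p(\gamma_0)\,dp(\gamma_1)\wedge dp(\gamma_2).$$
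Since $c$ is cyclically invariant, the density of $\Omega$ is $\frac13\mathbb E[c\cdot\det]$, with the determinant of Lemma 4.1. That lemma and (4.1) give
$$\int_S|\Omega|\le\frac N{2\pi}\int_S\mathbb E|\xi|^2\,dx\,dy\le2N(K_B+D+L)\cdot C.\tag{4.2}$$

**Step 2: comparison with the degree.** Let $S'\subset S$ be the complement of small discs around the punctures. We claim that
$$N\tau\cdot C\le\Big|\int_{S'}\Omega\Big|+\frac N2\int_{\partial S'}\|dp\|_{\ell^1}.\tag{4.3}$$
A trivialization of $\mathscr L$ on $C\setminus\{x_0\}$ lifts the monodromy to a homomorphism $\pi_1(S)\to\widetilde G$. The boundary loops map to elements $z^{k_i}\mathfrak m_i$, where the $\mathfrak m_i$ are meridians, possibly trivial, and $\sum k_i=\pm\deg\mathscr L|_C=\pm N\tau\cdot C$.

Cover $S'$ by finitely many discs. On one lift of each disc, truncate $p$ to a finite subset of $\Gamma$ and renormalize. Extend equivariantly and glue with a partition of unity. This approximates $p$ in $C^1$, as a map to $\ell^1$, by equivariant maps with locally finite support. So it suffices to prove (4.3) for such maps. The same gluing lifts $p$ to an equivariant family $\tilde p$ of probability measures on $\widetilde G$ with locally finite support.

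The one-form $\beta=\sum h(a,b)\,\tilde p(a)\,d\tilde p(b)$ descends to $S'$. Since $\sum\tilde p=1$, we have $d\beta=\Omega$. Along the $i$-th boundary loop, take $u$ from Lemma 3.4 and write
$$\beta=d\Big(\sum u(b)\tilde p(b)\Big)+\sum\big[h(a,b)+u(a)-u(b)\big]\tilde p(a)\,d\tilde p(b).$$
The first term integrates to $k_i$. The bracket descends to $G^2$ and is bounded by $N/2$. Stokes' theorem now gives (4.3).

**Step 3: the boundary term.** We have $\|\nabla p\|_{\ell^1}^2\le\mathbb E|\xi|^2$, which is integrable by (4.1). By the length–area argument, the circles in $\partial S'$ can be chosen so that the last term of (4.3) is arbitrarily small. The proposition follows from (4.2). ∎

### 4.2. Existence of sections

For the rest of this section, $\theta$ is a nef $\mathbb R$-divisor with $\theta^d=0$, and $\alpha=\theta^{d-1}$. If $d=1$, then $\alpha=[B]$.

The group $G$ is residually finite. Choose nested normal subgroups of finite index in $\Gamma$ with trivial intersection. Let $\pi_j:(B_j,D_j)\to(B,D)$ be corresponding covers, of degrees $n_j$.

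**Proposition 4.3.** *Let $L_0$ be a Cartier divisor with $(\frac12K_B+L_0)\cdot\alpha>0$. Then there are line bundles $L$ satisfying the hypothesis of Proposition 4.2, with $L\cdot\alpha$ arbitrarily close to $L_0\cdot\alpha$.*

*Proof.* **Step 1: uniform Bergman estimates.** For a line bundle $M$ on $B$, put
$$b_j(M)=h^0(K_{B_j}+\pi_j^*M)/n_j.$$
The Bergman measure of this space of sections is Galois invariant. It descends to a measure $\beta_j$ on $V$ of mass $b_j(M)$.

Take a unit polydisc on which $M$ is trivial and $D=\{x_1\cdots x_k=0\}$. On the complement of $D$, the unitary local system $\pi_{j*}\mathbb C$ is an orthogonal sum of $n_j$ local systems of rank one, with exponents $\lambda\in(0,1]^k$. The $L^2$ holomorphic $d$-forms with values in such a summand are $x_1^{\lambda_1-1}\cdots x_k^{\lambda_k-1}$ times holomorphic forms. Expanding in monomials, we find that on the polydisc of radius $1/2$ the density of $\beta_j$ is at most
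$$\frac{C_M}{n_j}\sum_\lambda\prod_{i=1}^k\big(1+\lambda_i|x_i|^{2\lambda_i-2}\big),$$
with $C_M$ independent of $j$. Each factor has bounded integral, so $\sup_jb_j(M)<\infty$.

The covering is Galois, so each $\lambda_i$ is equidistributed in some set $\{1/e,2/e,\dots,1\}$. The mass of $\{|x_i|<\varepsilon\}$ is therefore $O(\varepsilon^2+\int_0^1\varepsilon^{2t}dt)$. This tends to zero with $\varepsilon$, uniformly in $j$.

**Step 2: Riemann–Roch.** The function $\chi_j(M)=\chi(K_{B_j}+\pi_j^*M)/n_j$ is a polynomial of degree at most $d$ in the numerical class of $M$. For ample $M$ it equals $b_j(M)$, by Kawamata–Viehweg vanishing. Step 1 and interpolation show that its coefficients are bounded independently of $j$.

Put $K_j=\pi_{j*}K_{B_j}/n_j$, so that $K_B\preceq K_j$. Since $\theta^d=0$, Riemann–Roch gives
$$\chi_j(s\theta+M)=\frac{s^{d-1}}{(d-1)!}\big(M+\tfrac12K_j\big)\cdot\alpha+O(s^{d-2}),$$
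uniformly in $j$ and for $M$ in a bounded set.

By Dirichlet's theorem there are line bundles $L\equiv s\theta+L_0+\eta$ with $s\to\infty$ and $\eta\to0$. They satisfy $L\cdot\alpha\to L_0\cdot\alpha$. Fix a very ample $A$ with $L_0+A$ ample. Then $L+A$ and $L+2A$ are ample for large $s$. The Koszul complex of two general sections of $A$ gives
$$b_j(L)\ge2b_j(L+A)-b_j(L+2A)\ge\frac{s^{d-1}}{(d-1)!}\big(L_0+\eta+\tfrac12K_B\big)\cdot\alpha-O(s^{d-2}).$$
So $\inf_jb_j(L)>0$ when $s$ is large. Fix such an $L$.

**Step 3: the limit.** By Step 1, a fixed compact subset of $V$ has $\beta_j$-mass bounded below. Hence the Bergman density is bounded below at some point of this set, and at all points above it. We obtain sections of norm one whose pullbacks to $\widetilde V$ are bounded below at points of a fixed compact set.

Every compact subset of $\widetilde V$ injects into $B_j$ for large $j$. By Montel's theorem and Fatou's lemma, a subsequence of these pullbacks converges to a nonzero $L^2$ form. ∎

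**Theorem 4.4.** *If $g\ge4$ and $\tau\cdot\alpha>0$, then $\tau\cdot\alpha\le(K_B+D)\cdot\alpha$.*

*Proof.* Removing components of $D$ only strengthens the assertion, so assume that $D$ is exactly the locus of singular fibers.

Let $R$ be a Cartier divisor with $R\cdot\alpha>0$. Some integer multiple $L_0$ of $R$ satisfies $0<(\frac12K_B+L_0)\cdot\alpha\le R\cdot\alpha$. Propositions 4.2 and 4.3 give
$$\tau\cdot\alpha\le(K_B+D)\cdot\alpha+(D+2R)\cdot\alpha.\tag{4.4}$$
We apply (4.4) on covers and divide by their degrees. By (2.1), it suffices to make the normalized last term arbitrarily small.

Suppose first that $D\cdot\alpha>0$. The local monodromies are nontrivial multitwists and have infinite order. So the ramification indices of $\pi_j$ along $D$ tend to infinity, and $D_j\cdot\pi_j^*\alpha/n_j\to0$. Take $R=D_j$ on $B_j$.

Suppose now that $D\cdot\alpha=0$. Then every boundary component of every cover has degree zero on the pullback of $\alpha$. Funar and Pitsch [FP22] proved that, for $g\ge4$, central extensions of $G$ by $\mathbb Z$ are residually finite. So $\widetilde G$ has finite quotients $Q$ in which $z$ has arbitrarily large order $r$.

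On the covering $V'\to V$ defined by $Q/\langle z\rangle$, there is a homomorphism $\pi_1(\mathscr L^\times|_{V'})\to\mathbb Z/r$ sending the fiber loop to a generator. By the Gysin and Kummer sequences, $\mathscr L|_{V'}$ has an algebraic $r$-th root. Extend this root to a line bundle $R$ on the compactification. Its normalized degree is $N\tau\cdot\alpha/r$, which is positive and arbitrarily small. ∎

## 5. Optimal Arakelov inequalities

### 5.1. Higgs sheaves and subadjunction

**Lemma 5.1.** *Let $(B,D)$ carry a stable family that is smooth over $V$. Let $C\not\subset D$ be a smooth projective curve in $B$ on which $\mathscr E=\Omega^1_B(\log D)|_C$ is nef. Then*
$$\tfrac56\,\tau\cdot C\le\max\{\mu_{\max}(\mathscr E),\ \tfrac23\deg\mathscr E\}.$$

*Proof.* We pass freely to finite covers of $C$, dividing degrees by the degree of the cover. Let $f:X\to C$ be the family, and let $\ell<\kappa\cdot C/(4g-4)=\frac5{12}\tau\cdot C$ be rational. Choose a line bundle $L$ of degree $\ell$.

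The bundle $\omega\otimes f^*L^{-1}$ has positive square and positive fiber degree, so it is big. Extract a root of a section of one of its powers and apply semistable reduction. We obtain a semistable family $f':X'\to C$, a generically finite $\pi:X'\to X$, and a nonzero map $\pi^*(\omega^{-1}\otimes f^*L)\to\mathcal O_{X'}$. It induces
$$L\hookrightarrow f'_*\omega_{X'/C},\qquad\rho:L\otimes R^1f_*\omega^{-1}\to R^1f'_*\mathcal O_{X'}.$$
Comparing the cotangent sequences of $f$ and $f'$ shows that the Higgs field on $L$ is the Kodaira–Spencer map of $f$ followed by $\rho$.

That Kodaira–Spencer map factors through $\mathscr E^\vee\to R^1f_*\omega^{-1}$. Write the image of $L\otimes\mathscr E^\vee$ under $\rho$ as $L\otimes\mathscr F^\vee$, where $\mathscr F\subset\mathscr E$ has rank $k$. The saturation of $L\oplus(L\otimes\mathscr F^\vee)$ is a Higgs subsheaf of the logarithmic system of Hodge bundles of $f'$, so it has nonpositive degree [Sim90]. Hence
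$$(k+1)\ell\le\deg\mathscr F.$$
For $k\le1$ this gives $2\ell\le\mu_{\max}(\mathscr E)$. For $k\ge2$ it gives $2\ell\le\frac23\deg\mathscr E$. Let $\ell$ tend to $\frac5{12}\tau\cdot C$. ∎

**Lemma 5.2.** *Let $Y$ be a normal projective variety carrying a generically smooth stable family. Let $\Theta\ge0$ be a $\mathbb Q$-divisor with $K_Y+\Theta$ $\mathbb Q$-Cartier, having coefficient at least one along the divisor of singular fibers. Let $W$ be a positive dimensional lc center, with $(Y,\Theta)$ lc at its generic point. Then there is a finite surjection $W'\to W$ from a normal variety such that*
$$(K_Y+\Theta)|_{W'}\sim_{\mathbb Q}K_{W'}+\Theta_{W'}+M.$$
*Here $M$ is the pushforward of a nef divisor on a birational model. The divisor $\Theta_{W'}$ is effective, and has coefficient at least one along every prime divisor where the number of nodes exceeds its generic value on $W'$.*

*Proof.* Take a $\mathbb Q$-factorial dlt blow-up $Y'\to Y$ [FH23, Thm. 2.10]. The pullback of $K_Y+\Theta$ is $K_{Y'}+\Theta'+R$, where $(Y',\Theta')$ is dlt and $R\ge0$ lies over the non-lc locus. The divisor $\lfloor\Theta'\rfloor$ contains all exceptional divisors and the strict transforms of all components of coefficient at least one. In particular it contains the divisor of singular fibers.

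Some lc stratum $E$ of $(Y',\Theta')$ maps onto $W$, and $E\not\subset\operatorname{Supp}R$. By dlt adjunction [Kol13, §4.2], $E$ is normal and the pullback of $K_Y+\Theta$ restricts to $K_E+\Theta_E$ with $\Theta_E\ge0$. This pair is lc over the generic point of $W$. Let $J$ be the intersection of $E$ with the components of $\lfloor\Theta'\rfloor$ not containing it. Then $J$ is a divisor and $\Theta_E\ge J$.

The number of nodes is constant on $E\setminus J$. Indeed, near a point of $E\setminus J$, each node persists along a divisor of $Y'$. This divisor is a union of germs of components of $\lfloor\Theta'\rfloor$. These components are normal, hence analytically irreducible, and they all contain $E$.

Let $E\to W'\to W$ be the Stein factorization. The canonical bundle formula for lc-trivial fibrations [FG14, Thm. 3.6] gives the displayed formula. The coefficient of a prime divisor $Q$ in $\Theta_{W'}$ is one minus the lc threshold of its pullback over the generic point of $Q$. It is nonnegative because $\Theta_E\ge0$. If the number of nodes jumps along $Q$, then the preimage of $Q$ lies in $J$, and the threshold is nonpositive. ∎

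### 5.2. Proof of Theorem 1.1

**Theorem 5.3.** *Let $(B,D)$ be an snc pair. Consider a family of stable curves of genus $g\ge2$ over $V$, all of whose fibers have the same number of nodes. If $\Lambda$ is a nef $\mathbb R$-divisor and $K_B+D+\Lambda$ is pseudo-effective, then*
$$\tau\preceq K_B+D+\Lambda.$$

*Proof.* We argue by induction on $d$, for all $g$ at once. There is nothing to prove for $d=0$. By (2.1), we may pass to covers. We may also modify $B$ birationally and add the exceptional divisors to $D$.

**Step 1: reduction to smooth fibers of genus at least four.** After a cover, the normalization of the family is a disjoint union of smooth families of pointed curves. Let $\chi_i>0$ be their log canonical degrees, and $\kappa_i$ their logarithmic kappa classes. Then $\sum\chi_i=2g-2$ and $\sum\kappa_i=\kappa$. So $\tau$ is a convex combination of the classes $\frac65\kappa_i/\chi_i$, and it suffices to bound each of these.

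Take a Galois covering of one fiber of the $i$-th family, branched only at the marked points. By residual finiteness we can make its genus at least four and its ramification indices $e_l$ arbitrarily large. After a cover of the base it extends to a smooth family. This is the Kodaira–Parshin construction.

The stable extension of the new family is an admissible cover [ACV03]. Its dualizing sheaf is the pullback of $\omega+\sum(1-1/e_l)\Sigma_l$, where the $\Sigma_l$ are the marked sections. Writing $\psi_l$ for their cotangent classes, the class $\tau$ of the new family is
$$\frac65\cdot\frac{\kappa_i-\sum\psi_l/e_l^2}{\chi_i-\sum1/e_l}.$$
This tends to $\frac65\kappa_i/\chi_i$ as all $e_l\to\infty$. So we may assume that the fibers are smooth and that $g\ge4$.

**Step 2: reduction to maximal variation.** We may assume that the family is induced by morphisms $B\xrightarrow{\phi}Z\to\overline M$. Here $\phi$ is surjective, $Z\to\overline M$ is generically finite onto its image, and the locus $D_Z$ of singular fibers makes $(Z,D_Z)$ an snc pair. Theorem 2.2(1), applied to $\phi^*\Omega_Z^1(\log D_Z)$, gives
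$$\phi^*(K_Z+D_Z)\preceq K_B+D+\Lambda.$$
By Theorem 2.2(2), we may replace $(B,D,\Lambda)$ by $(Z,D_Z,0)$.

**Step 3: the nef threshold.** Let $A$ be a general ample $\mathbb Q$-divisor with small coefficients. It suffices to show that $\tau\preceq K_B+D+A$.

The divisor $D+A$ is $\mathbb Q$-linearly equivalent to a klt boundary, and every divisor is big over the image of $B$ in $\overline M$. By [BCHM10], the pair $(B,D+A)$ has an lc model $(Y,\Delta)$ over $\overline M$. Thus $B\dashrightarrow Y$ is a birational contraction, $(Y,\Delta)$ is lc, and $P=K_Y+\Delta$ is ample over $\overline M$. On a common resolution, $K_B+D+A$ exceeds $P$ by an effective divisor. So it is enough to show that $P-\tau$ is nef on $Y$.

Put
$$r_0=\inf\{r:P+r\tau\text{ is ample}\},\qquad\theta=P+r_0\tau.$$
The class $\tau$ is nef and big, so $r_0$ is finite. The class $\theta$ is nef and not ample, while $\theta+r\tau$ is ample for every $r>0$. We must prove that $r_0\le-1$. Suppose that $r_0>-1$, and let $\nu$ be the largest integer with $\theta^\nu\tau^{d-\nu}>0$.

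**Case $\nu=d-1$.** Put $\alpha=\theta^{d-1}$, so that $\theta\cdot\alpha=0$ and $\tau\cdot\alpha>0$. Apply Theorem 4.4 on a log resolution of $Y$, with the locus of singular fibers as boundary. By the projection formula,
$$\tau\cdot\alpha\le P\cdot\alpha=-r_0\,\tau\cdot\alpha.$$
This contradicts $r_0>-1$.

**Case $\nu\le d-2$.** For a large integer $s$, choose $r\in[1,\frac32]$ so that $H=s\theta+r\tau$ is rational. Both $H$ and
$$H-P=(s-1)\theta+(r+r_0)\tau$$
are ample. Expanding in powers of $s$, we get
$$\frac{H^d}d=\Big(\frac r{d-\nu}+o(1)\Big)\tau\cdot H^{d-1},\qquad P\cdot H^{d-1}=\big(-r_0+o(1)\big)\tau\cdot H^{d-1}.\tag{5.1}$$

Let $C$ be a general complete intersection curve of high multiples of $H$. It lies in the open set where $Y\dashrightarrow B$ is an isomorphism. By Theorem 2.2(1) and the Mehta–Ramanathan theorem, $\mathscr E=\Omega^1_B(\log D)|_C$ is nef.

Add to $\Delta$ a general $\mathbb Q$-divisor in the class $H-P$, keeping the pair lc. Theorem 2.2(3), Mehta–Ramanathan and (5.1) give
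$$\mu_{\max}(\mathscr E)\le\big(\tfrac34+o(1)\big)\tau\cdot C<\tfrac56\,\tau\cdot C.$$
Lemma 5.1 therefore yields $\frac56\tau\cdot C\le\frac23\deg\mathscr E\le\frac23P\cdot C$. Letting $s\to\infty$ in (5.1) gives $r_0\le-\frac54$, a contradiction.

**Case $\nu=d$.** Now $\theta$ is nef and big but not ample. Its augmented base locus is nonempty, and equals the union of the positive dimensional subvarieties on which $\theta$ is not big [Bir17]. Let $W$ be an irreducible component of this locus. Then $w=\dim W$ satisfies $0<w<d$, and $\theta|_W$ is not big.

Choose a small ample $\mathbb R$-divisor $A'$ such that $\theta-A'$ is rational and has stable base locus $\mathbf B_+(\theta)$. Let $\mathfrak b$ be the base ideal of a sufficiently divisible multiple of $\theta-A'$. Let $t\ge0$ be the lc threshold of $\mathfrak b$ with respect to $(Y,\Delta)$ at the generic point of $W$. It is computed by a divisor whose center contains $W$ and lies in the base locus, so this center is $W$.

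Let $\Xi$ be $t$ times the average of sufficiently many general members of this linear system. Then $W$ is an lc center of $(Y,\Delta+\Xi)$, and $\Xi\equiv a(\theta-A')$ for some $a\ge0$.

Let $W'$ be given by Lemma 5.2. Take a resolution $W''\to W'$ on which the exceptional locus, together with the locus where the number of nodes jumps, is an snc divisor $D''$. Since $\theta+\tau$ is ample on $Y$, the class $K_{W''}+D''+s\theta+s\tau$ is pseudo-effective for some positive integer $s$. Apply the induction hypothesis successively with $\Lambda=s\theta+j\tau$, for $j=s,s-1,\dots,0$. This gives
$$\tau\preceq K_{W''}+D''+s\theta.$$

Let $k<w$ be the numerical dimension of $\theta|_W$, and put $\alpha=\theta^k(\theta+\tau)^{w-1-k}$ on $W''$. Then $\theta\cdot\alpha=0$ and $\tau\cdot\alpha>0$. Divisors exceptional over $W'$ have degree zero on $\alpha$. By Lemma 5.2,
$$\tau\cdot\alpha\le(K_{W''}+D'')\cdot\alpha\le(P+a\theta-aA')\cdot\alpha\le-r_0\,\tau\cdot\alpha.$$
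This is again a contradiction. ∎

Taking $\Lambda=0$ proves the inequality in Theorem 1.1. The next example shows that it is optimal.

**Example 5.4.** Fix $g\ge2$. By (Q4) and scaling, there is a quadratic differential with simple zeros all of whose saddle connections have periods in $2\mathbb Z[i]$. Integrating its square root from a zero gives a map to $(\mathbb C/2\mathbb Z[i])/\{\pm1\}\cong\mathbb P^1$. This map is branched over four points, and every ramification index over them is $2$ or $3$.

Let the cross-ratio of the four points vary. Over a cover $(C,D_C)$ of $(\mathbb P^1,\{0,1,\infty\})$, of some degree $k$, we obtain a family of admissible covers $f:X\to C$. Note that $\deg(K_C+D_C)=k$.

On the universal curve over $\overline M_{0,4}$, with marked divisor $\Sigma$, the bundle $\omega^2(\Sigma)$ is the pullback of a line bundle of degree one. Hence
$$2K_{X/C}\sim Z+f^*L,\qquad\deg L=k,$$
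where $Z$ is the locus of ramification index three. The divisor $Z$ is étale over $C$ and avoids the nodes. So $K_{X/C}$ is relatively nef, and adjunction gives
$$0=(K_{X/C}+Z)\cdot Z=(3K_{X/C}-f^*L)\cdot(2K_{X/C}-f^*L)=6\deg\kappa-10(g-1)k.$$
Thus $\tau\equiv K_C+D_C$. This equality persists on the product of $C$ with an abelian variety of dimension $d-1$. The proof of Theorem 1.1 is complete.

### 5.3. Proof of Corollary 1.2

We first compare $f_*\omega^m_{X/B}$ with the stable direct image, working in codimension one on $B$. Let $\gamma:B'\to B$ be a cover carrying a stable model $f':X'\to B'$. Pulling back pluricanonical forms gives
$$\gamma^*f_*\omega^m_{X/B}\subset(f'_*\omega^m_{X'/B'})(mK_{B'/B}),\qquad K_{B'/B}\le\gamma^*D.$$
Outside $D_0$, the stable model already exists over $B$ and has canonical singularities. There $\gamma^*f_*\omega^m_{X/B}=f'_*\omega^m_{X'/B'}$. Therefore
$$c_1(f_*\omega^m_{X/B})\preceq\lambda_m+mr_mD_0.$$

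Mumford's formula gives $\lambda_m=\lambda_1+\binom m2\kappa$. The slope inequality [CH88], [Xia87] says that $g\kappa-4(g-1)\lambda_1$ has nonnegative degree on every generically smooth stable family over a curve. So this class is pseudo-effective, and
$$\lambda_m\preceq\tfrac5{12}\big(g+2m(m-1)(g-1)\big)\tau\preceq\tfrac5{12}\,mr_m\,\tau.$$
The second step uses $r_1=g$ and $r_m=(2m-1)(g-1)$ for $m\ge2$.

Now apply Theorem 5.3 with $\Lambda=0$. If $K_B+D$ is not pseudo-effective, use $\Lambda=(d+1)H$ instead. This is allowed because $K_B+(d+1)H$ is nef by the cone theorem.

Finally, in Example 5.4 we have $D_0=0$ and $\lambda_1$ is nef. For $m\ge2$ this gives
$$\frac{2m-2}{2m-1}\cdot\frac5{12}\,mr_m(K_B+D)\equiv\binom m2\kappa\preceq c_1(f_*\omega^m_{X/B}).$$
Letting $m\to\infty$ shows that $5/12$ is optimal. ∎

## References

[ACV03] D. Abramovich, A. Corti, A. Vistoli, *Twisted bundles and admissible covers*, Comm. Algebra 31 (2003).

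[Ara71] S. Arakelov, *Families of algebraic curves with fixed degeneracies*, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

[BCHM10] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BDPP13] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

[Bir17] C. Birkar, *The augmented base locus of real divisors over arbitrary fields*, Math. Ann. 368 (2017).

[CH88] M. Cornalba, J. Harris, *Divisor classes associated to families of stable varieties, with applications to the moduli space of curves*, Ann. Sci. École Norm. Sup. 21 (1988).

[CP19] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).

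[CS26] *Chern slope of Kodaira fibrations*, arXiv:2612.14898.

[dJ96] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[EKZ14] A. Eskin, M. Kontsevich, A. Zorich, *Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichmüller geodesic flow*, Publ. Math. IHÉS 120 (2014).

[FG14] O. Fujino, Y. Gongyo, *On the moduli b-divisors of lc-trivial fibrations*, Ann. Inst. Fourier 64 (2014).

[FH23] O. Fujino, K. Hashizume, *Existence of log canonical modifications and its applications*, Eur. J. Math. 9 (2023).

[FP22] L. Funar, W. Pitsch, *Finite quotients of symplectic groups vs mapping class groups*, North-West. Eur. J. Math. 8 (2022).

[GM91] F. Gardiner, H. Masur, *Extremal length geometry of Teichmüller space*, Complex Variables Theory Appl. 16 (1991).

[Gro82] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982).

[GT22] H. Guenancia, B. Taji, *Orbifold stability and Miyaoka–Yau inequality for minimal pairs*, Geom. Topol. 26 (2022).

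[Ham20] U. Hamenstädt, *Signature of surface bundles and bounded cohomology*, arXiv:2011.05792.

[HM79] J. Hubbard, H. Masur, *Quadratic differentials and foliations*, Acta Math. 142 (1979).

[Kaz75] D. Kazhdan, *On arithmetic varieties*, in Lie groups and their representations, Halsted, 1975.

[KM98] G. Koshevoy, K. Mosler, *Lift zonoids, random convex hulls and the variability of random vectors*, Bernoulli 4 (1998).

[KMS86] S. Kerckhoff, H. Masur, J. Smillie, *Ergodicity of billiard flows and quadratic differentials*, Ann. of Math. 124 (1986).

[Kol13] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.

[KT22] S. Kovács, B. Taji, *Arakelov inequalities in higher dimensions*, arXiv:2205.00761.

[KZ13] D. Korotkin, P. Zograf, *Tau function and the Prym class*, Contemp. Math. 593 (2013).

[Pfa26] C. Pfammatter, *Arakelov inequalities over higher-dimensional bases and the Kodaira–Spencer map*, arXiv:2612.23865.

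[She26] J. Shentu, *Arakelov inequality for families of pairs*, arXiv:2605.24323.

[Sim90] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[SK26] *The slope of Kodaira fibrations*, arXiv:2612.28609.

[Voj88] P. Vojta, *Diophantine inequalities and Arakelov theory*, appendix to S. Lang, Introduction to Arakelov theory, Springer, 1988.

[VZ02] E. Viehweg, K. Zuo, *Base spaces of non-isotrivial families of smooth minimal models*, in Complex geometry (Göttingen, 2000), Springer, 2002.

[VZ06] E. Viehweg, K. Zuo, *Numerical bounds for semi-stable families of curves or of certain higher-dimensional manifolds*, J. Algebraic Geom. 15 (2006).

[Xia87] G. Xiao, *Fibered algebraic surfaces with low slope*, Math. Ann. 276 (1987).

[Xu26] W.-Y. Xu, *Sharp Arakelov type inequalities and ball uniformization*, arXiv:2612.26052.
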